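\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}\newcommand{\om}{\omega}
\newcommand{\Emb}{\mathrm{Emb}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}\newcommand{\PU}{\mathrm{PU}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\cont}{\operatorname{cont}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cR}{\mathcal{R}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cU}{\mathcal{U}}\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

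\title[Space of symplectic ellipsoids]{The homotopy type of the space of symplectic ellipsoids in the ball, the plane and the quadric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be the open $4$-ball, the complex projective plane, or $S^2\times S^2$ with factors of equal area, and let $\Emb(a,M)$ be the space of symplectic embeddings of the ellipsoid $E(1,a)$ into $M$. Whether this space is empty is governed by the Fibonacci and Pell staircases. We prove that, when it is not empty and $a+1<c_1\cdot[\om]$, it is weakly equivalent to an explicit Zariski open set of jets of holomorphic curves. The inequality holds along the whole of both staircases. For the ball, the answer is the product of $\U(2)$ with a point, a sphere, a $2$-torus or a wedge of three spheres. For $S^2\times S^2$, the fundamental group can contain a free group of rank two. The key points are an embedding criterion valid for every tame almost complex structure, and the fact that only finitely many classes of smooth rational curves can make it fail.
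\end{abstract}

\maketitle

\section{Introduction}

This paper determines the integral homotopy type of the space of symplectic embeddings of a $4$-dimensional ellipsoid, in a range of sizes that contains the two classical infinite staircases. The target $M$ is one of the following:
\begin{itemize}
\item the projective plane $\CP^2(\mu)$, whose lines have area $\mu$;
\item the open ball $B(\mu)$ of capacity $\mu$, seen as the complement of a line in $\CP^2(\mu)$;
\item the quadric $Q(\mu)=S^2\times S^2$, with both factors of area $\mu$.
\end{itemize}
We write $M=X\setminus D$, where $(X,\om)$ is closed and $D$ is a line or is empty. Put $A=c_1\cdot[\om]$ and $e=c_1^2$. Thus $(A,e)=(3\mu,9)$ for the plane and the ball, $(A,e)=(4\mu,8)$ for the quadric, and $[\om]=(A/e)c_1$. For a real number $a>1$, let
\[
E=E(1,a)=\{\ell\le1\}\subset(\C^2,\om_0),\qquad \ell(x,y)=\pi|x|^2/a+\pi|y|^2 ,
\]
and let $\Emb(a,M)$ be the space of symplectic embeddings $E\to M$ with the $C^\infty$ topology. The sign $\simeq$ stands for weak homotopy equivalence.

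\subsection{Preliminary results}
Spaces of embedded balls in rational ruled surfaces were studied by Lalonde and Pinsonnault \cite{LP,Pi}. Anjos, Lalonde and Pinsonnault \cite{ALP} found their rational homotopy type above the critical capacity. Anjos, K\k{e}dra and Pinsonnault \cite{AKP1,AKP2} showed that up to four balls in $\CP^2$, or any number of balls of total capacity less than $\mu$, behave like configurations of points.

Less is known for ellipsoids. McDuff \cite{M2} proved that $\Emb(a,B(\mu))$ is connected, and Chaidez and Munteanu \cite{CM} found essential tori in some spaces of embeddings between ellipsoids. The existence problem is solved: $\Emb(a,M)$ is non-empty exactly when $\mu$ exceeds a number $c_M(a)$. For the ball and the plane, McDuff and Schlenk \cite{MSch} showed that the graph of $c_M$ has infinitely many steps, which accumulate at $a=(7+3\sqrt5)/2\approx6.85$. For the quadric, Frenkel and M\"uller \cite{FM} found steps accumulating at $a=3+2\sqrt2\approx5.83$. We use these computations only to see that our examples are non-empty.

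\subsection{The general framework}
Let $k$ be the largest integer smaller than $a$. Let $\cR$ be the set of classes of lines and conics if $X=\CP^2$, and the set of bidegrees $(1,0)$, $(0,1)$, $(1,1)$, $(2,1)$, $(1,2)$ if $X$ is the quadric. Consider triples made of a point $p\in M$, a complex frame of $T_pM$, and the $k$-jet $\gamma$ of a smooth holomorphic curve through $p$ tangent to the first vector of the frame. We denote by $\cV(a,M)$ the Zariski open set of triples such that
\[
\min\big(a,(C\cdot\gamma)_p\big)<\om(C)
\]
for every irreducible algebraic curve $C\subset X$ whose class lies in $\cR$. The main results assume that $\Emb(a,M)\ne\emptyset$ and $a+1<A$. The second hypothesis follows from the first when $a\le7$, or $a\le6$ for the quadric. The results are:
\begin{itemize}
\item Theorem~\ref{thm:main}, which states that $\Emb(a,M)\simeq\cV(a,M)$;
\item Theorem~\ref{thm:ball}, which gives $\Emb(a,B(\mu))\simeq\U(2)\times V$ and $\Emb(a,\CP^2(\mu))\simeq\PU(3)\times V$, where $V$ is a point, an odd sphere, a $2$-torus or a wedge of three spheres;
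\item Theorem~\ref{thm:quadric}, which gives $\Emb(a,Q(\mu))\simeq\SO(3)^2\times T^2\times(S^1\vee S^1)$ near the end of the Pell staircase.
\end{itemize}
In particular, the infinitely many steps of the Fibonacci staircase produce only finitely many homotopy types. The changes occur when $\mu$ crosses the area of a line or half the area of a conic with prescribed contact, not at the steps. The proof has three parts.

\begin{trivlist}
\item[\textit{Step 1.}] We identify $\Emb(a,M)$ with a homotopy fiber of the space of pairs formed by an almost complex structure $J$ and a holomorphic chart that no $J$-curve obstructs. This needs no upper bound on $a$.
\item[\textit{Step 2.}] We show that an obstructing curve has its class in $\cR$. A count of lattice points under a Newton polygon handles all the steps of a staircase at once.
\item[\textit{Step 3.}] We show that the homotopy type of the set of unobstructed jets does not depend on $J$.
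\end{trivlist}

The passage from forms to almost complex structures in Step~1 is McDuff's \cite{M1}, and is also the basis of \cite{LP,ALP,AKP2}. The criterion that we need is of Nakai--Moishezon type. Related criteria appear in \cite{Zh,TWZZ,OAI}, and weighted Seshadri constants are linked to ellipsoids in the integrable case in \cite{DHKRS,Ev}. Our proof of it uses Sullivan's duality \cite{Su}, Demailly's generalized Lelong numbers \cite{De}, and an averaging of curves in the spirit of \cite{Ca}. The nodal cubic of Step~2 also plays a central role in \cite{DHKRS}.

We do not compute the homotopy type when $a+1\ge A$. Step~1 remains valid there, but singular curves can obstruct.

\subsection{Plan of the paper}
Sections~\ref{se:model}, \ref{se:curves} and \ref{se:type} carry out the three steps. Section~\ref{se:explicit} computes the resulting homotopy types and cohomology rings. The two appendices prove the embedding criterion.

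\section{Ellipsoids and almost complex structures}\label{se:model}

\subsection{Curves and charts}
Let $\cS$ be the path component of $\om$ in the space of symplectic forms in the class $[\om]$ that are positive on $D$. Let $\cA$ be the space of almost complex structures that are tamed by some form in $\cS$ and make $D$ holomorphic. It contains the standard structure $i$.

A \emph{curve} will be an irreducible closed $J$-holomorphic curve. A \emph{cycle} is a finite sum of curves with positive multiplicities. We use positivity of intersections, the adjunction inequality and Gromov compactness as in \cite{MS}. Call a class $R\neq0$ \emph{non-negative} if its degree, or both entries of its bidegree, are non-negative, and put $r(R)=(R^2+c_1(R))/2$. We need the following existence theorem \cite{Gr,Ta,LL}.

\smallskip
\noindent(G) \emph{For every $J\in\cA$ and every non-negative class $R$, there is a cycle of class $R$ through any $r(R)$ points.}
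\smallskip

On the quadric the two fiber classes have minimal area, so they are represented by curves through every point. Hence, in all cases, every curve has a non-negative class.

Let $\cC$ be the space of pairs $(J,\varphi)$, where $J\in\cA$ and $\varphi$ is a germ at $0$ of a $J$-holomorphic embedding $\C^2\to M$. We write $p=\varphi(0)$. A family of germs means a family defined on a common neighborhood of $0$, and weak equivalences are tested on families over compact polyhedra.

In the chart $\varphi$ a cycle has a holomorphic equation. If a sequence of pairs converges within a compact family and cycles converge with them, the equations can be chosen to converge uniformly near $0$. It suffices to take Weierstrass polynomials in a generic direction.

Give the monomial $x^iy^j$ the weight $i+aj$, and let $\delta_t(x,y)=(tx,t^ay)$. For a cycle $C$, let $v(C)$ be the least weight that occurs in its equation. The function $v$ is additive. The Newton polygon of a branch is a segment, so
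\begin{equation}\label{eq:branches}
v(C)=\sum_{\text{branches}}\min(a\ord x,\ \ord y).
\end{equation}
On a branch, $x^iy^j$ has order at least $(i+aj)\min(\ord x,\ord y/a)$. Two cycles without common component therefore satisfy
\begin{equation}\label{eq:bezout}
C\cdot C'\ \ge\ (C\cdot C')_p\ \ge\ v(C)v(C')/a .
\end{equation}
For a smooth curve, $v(C)$ is the minimum of $a$ and the order of contact of $C$ with the $x$-axis. Let $N(w)$ be the number of monomials of weight less than $w$.

\begin{lemma}\label{le:exist}
Let $(J,\varphi)\in\cC$ and let $R$ be non-negative. If $N(w)\le r(R)$, there is a cycle $\Gamma$ of class $R$ with $v(\Gamma)\ge w$. The same holds with $a$ replaced by any weight $b\ge1$.
\end{lemma}
\begin{proof}
Choose $N(w)$ points $q_l\in\C^2$ such that no non-zero combination of monomials of weight less than $w$ vanishes at all of them. By (G), for small $t$ there is a cycle through the points $\varphi(\delta_tq_l)$. Along a sequence $t\to0$ these cycles converge to a cycle $\Gamma$, and their equations $f_t$ converge to an equation of $\Gamma$.

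Let $P_t$ be the part of $f_t$ of weight less than $w$. Since $f_t(\delta_tq_l)=0$, we have $P_t(\delta_tq_l)=O(t^w)$. So the coefficients of $P_t\circ\delta_t$ are $O(t^w)$, and those of $P_t$ tend to zero.
\end{proof}

\subsection{The embedding criterion}
We say that a curve $C$ \emph{obstructs} $(J,\varphi)$ if $v(C)\ge\om(C)$. Let $\cU\subset\cC$ be the set of unobstructed pairs. Let $\cW$ be the space of pairs $(J,\varphi)$, where now $\varphi$ is an embedding of the whole of $E$ in $M$, such that $\varphi^*J=i$ and $\varphi^*\Omega=\om_0$ for some $\Omega\in\cS$ taming $J$.

\begin{thm}\label{thm:criterion}
Assume that $[\om]^2>a$.
\begin{enumerate}
\item The germ of a pair in $\cW$ is unobstructed.
\item If $(J,\varphi)\in\cW$, then $(J,\varphi\circ\delta_t)\in\cW$ for all $t\in(0,1]$.
\item If $(J,\varphi)\in\cU$, then $(J,\varphi\circ\delta_t)\in\cW$ for all small $t>0$.
\end{enumerate}
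\end{thm}

The proof is given in the appendices. The hypothesis is the volume inequality, and it holds whenever $\Emb(a,M)\neq\emptyset$.

\begin{thm}\label{thm:model}
If $[\om]^2>a$, then $\Emb(a,M)$ is weakly equivalent to the homotopy fiber of $\cU\to\cA$. Moreover, in any compact family of pairs the unobstructed ones form an open set.
\end{thm}
\begin{proof}
Let $\cF$ be the space of pairs $(\Omega,\varphi)$ with $\Omega\in\cS$ and $\varphi:E\to(M,\Omega)$ a symplectic embedding. Moser's argument can be carried out so as to preserve $D$. It shows that $\cF\to\cS$ is a fibration with fiber $\Emb(a,M)$.

Let $\cT\subset\cS\times\cA$ be the space of tame pairs $(\Omega,J)$. Let $\cH$ be the space of triples $(\Omega,J,\varphi)$ with $(\Omega,J)\in\cT$ and with $\varphi:E\to M$ both symplectic and holomorphic. There is a commutative diagram
\[
\begin{array}{ccccccc}
\cF&\longleftarrow&\cH&\longrightarrow&\cW&\longrightarrow&\cU\\
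\downarrow&&\downarrow&&\downarrow&&\downarrow\\
\cS&\longleftarrow&\cT&\longrightarrow&\cA&=&\cA
\end{array}
\]
and we check that its horizontal maps are weak equivalences. The two maps pointing left forget a tame structure that is prescribed on $\varphi(E)$, or nowhere, and preserves $TD$. This is a contractible choice.

The maps $\cT\to\cA$ and $\cH\to\cW$ have convex fibers, and they have local sections. For the second map, take $(J',\varphi')$ close to $(J,\varphi)$ and push $\Omega$ forward by a small diffeomorphism, supported in $M$, that carries $\varphi$ to $\varphi'$. The new form tames $J'$. Partitions of unity then show that both maps are equivalences. The same argument shows that membership in $\cW$ is an open condition.

Finally, take a compact family in $\cU$ with a lift to $\cW$ over a closed subfamily. Replace $\varphi$ by $\varphi\circ\delta_t$ and let $t$ decrease from $1$. This does not change $v$, and the lift stays in $\cW$ by (2). For small $t$ all the germs are represented on $E$. The parameters for which $(J,\varphi\circ\delta_t)\in\cW$ form an open set, which grows as $t$ decreases by (2). By (3) these sets cover the family, so one of them is everything. Thus $\cW\to\cU$ is a weak equivalence. The same open sets, together with (1), prove the last assertion.
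\end{proof}

\section{The obstructing curves}\label{se:curves}

From now on we assume that $\Emb(a,M)\ne\emptyset$. Then some pair is unobstructed, and applying Lemma~\ref{le:exist} to it gives
\begin{equation}\label{eq:robust}
N(w)\le r(R)\quad\Longrightarrow\quad w<\om(R)
\end{equation}
for every non-negative class $R$. Taking $w=1$ shows that $\mu>1$, so $A>3$. We have $r(c_1)=e$ and $N(a+1)=\lceil a\rceil+2$. Hence $a+1<A$ holds automatically when $a\le e-2$.

\begin{prop}\label{prop:classes}
Assume that $a+1<A$. If a curve $C$ obstructs a pair $(J,\varphi)\in\cC$, then its class lies in $\cR$.
\end{prop}
\begin{proof}
We first show that $C$ is a component of a cycle $\Gamma$ of class $c_1$.

\smallskip
\noindent\emph{The case $a\le e-2$.} Lemma~\ref{le:exist} gives $\Gamma$ with $v(\Gamma)\ge a+1$. With $b=\lceil a\rceil$, the equation of $\Gamma$ lies in the ideal $(x^{b+1},xy,y^2)=(x,y)(x^b,y)$. Suppose that $C$ is not a component of $\Gamma$.

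Pass to the coordinates $x'=x+cy$ and $y'=y+c'x^b$, with $c$ and $c'$ generic. This does not change $v$. On each branch of $C$, the equation of $\Gamma$ now vanishes to order at least $\ord x'+\ord y'$. Let $(\alpha,0)$ and $(0,\beta)$ be the ends of the Newton polygon of $C$ in these coordinates. Summing over the branches gives
\[
\alpha+\beta\le(C\cdot\Gamma)_p\le c_1(C).
\]

Let $S$ be the area under the polygon, and let $I$ be the number of lattice points strictly under it and off the axes. By Kouchnirenko's inequality \cite{Ko}, the Milnor number of $C$ at $p$ is at least $2S-\alpha-\beta+1$. By Pick's formula, this is at least $2I$. Milnor's formula then shows that the $\delta$-invariant of $C$ at $p$ is at least $I$, and adjunction gives
\[
I\le\tfrac12\big(C^2-c_1(C)\big)+1 .
\]
Every monomial of weight less than $v(C)$ lies strictly under the polygon. Therefore
\[
N(v(C))\le I+\alpha+\beta-1\le\tfrac12\big(C^2+c_1(C)\big)=r(C).
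\]
By \eqref{eq:robust} we get $v(C)<\om(C)$, a contradiction.

\smallskip
\noindent\emph{The case $a>e-2$.} Put $w=e-1$ if $a\le e-1$, and $w=\min(a,e)$ otherwise. Then $N(w)\le e$, and $w\ge ea/(a+1)>ea/A$. Choose $\Gamma$ with $v(\Gamma)\ge w$. If $C$ is not a component of $\Gamma$, then \eqref{eq:bezout} gives
\[
v(C)\le a\,c_1(C)/w<(A/e)\,c_1(C)=\om(C),
\]
again a contradiction.

\smallskip
All components of $\Gamma$ have non-negative classes, and adjunction excludes the bidegrees $(2,0)$ and $(0,2)$. So either the class of $C$ lies in $\cR$, or $C=\Gamma$. In the latter case $C$ has arithmetic genus one, so at $p$ it is smooth or has a node or an ordinary cusp. Its equation then contains one of $x$, $y$, $x^2$, $xy$, $x^3$. This gives $v(C)\le\max(a+1,3)<A=\om(C)$, and $C$ does not obstruct.
\end{proof}

\section{Homotopy type of the space of embedded ellipsoids}\label{se:type}

\begin{thm}\label{thm:main}
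If $\Emb(a,M)\ne\emptyset$ and $a+1<A$, then $\Emb(a,M)\simeq\cV(a,M)$.
\end{thm}

Let $P$ be the space of polynomials $f=f_2x^2+\dots+f_kx^k$, and put $\sigma_f(x,y)=(x,y+f(x))$. Define
\[
\widehat\cU=\{(J,\varphi,g,f)\in\cC\times\GL_2(\C)\times P\ :\ (J,\varphi\circ g\circ\sigma_f)\in\cU\}.
\]
The main point is to show that $\widehat\cU\to\cC$ behaves like a fibration. We do this with a stratification by orders of contact.

\subsection{Osculating curves}
Fix $(J,\varphi,g,f)$. For a cycle $\Gamma$, let $\cont(\Gamma)$ be the order of vanishing of its equation along the $x$-axis of the chart $\varphi\circ g\circ\sigma_f$. By the \emph{datum of order $1$} we mean $g$, and by the \emph{datum of order $j\ge2$} we mean $f_j$. The condition $\cont(\Gamma)\ge s$ involves only the data of order less than $s$.

Every $R\in\cR$ satisfies $r(R)=c_1(R)-1=R^2+1$, and its curves are embedded spheres. Call a cycle of class $R$ \emph{osculating} if its contact is at least $r(R)$. Such a cycle exists, by Lemma~\ref{le:exist} with $b=w=r(R)$. Call $R$ \emph{regular} if it has an osculating curve, and denote this curve by $C_R$.

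If $R$ is regular, then $C_R$ is the only osculating cycle of class $R$. Indeed, any other one would meet it at $p$ with multiplicity at least $R^2+1$. Consequently $C_R$ depends only on $(J,\varphi)$ and the data of order less than $r(R)$. By Gromov compactness, its jets at $p$ vary continuously over the set where $R$ is regular.

\begin{lemma}\label{le:regular}
A class $R\in\cR$ fails to be regular if and only if it is a sum of at least two regular classes $R_l$ with $\sum_l\cont(C_{R_l})\ge r(R)$.
\end{lemma}
\begin{proof}
Such a sum is an osculating cycle that is not a curve, so $R$ is not regular by uniqueness. Conversely, suppose that $R$ is not regular, and take an osculating cycle. It has at least two components, counted with multiplicity, and their classes lie in $\cR$. Replace any component that is not osculating by an osculating cycle of the same class. This increases the contact. Repeat until all the components are osculating.
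\end{proof}

\subsection{The stratification}
Say that $R$ is \emph{active at order $j$} if it is regular, $r(R)\le j$, and $\cont(C_R)\ge j$. An active class determines a \emph{special value} of the datum of order $j$, namely the one for which $\cont(C_R)>j$. For $j\ge2$ this is a complex number. At order $1$ the active classes are the two fibers of the quadric, and the special value is a direction for the first column of $g$.

Distinct active classes have distinct special values. Otherwise $C_R$ and $C_{R'}$ would meet with multiplicity at least $j+1\ge\max(c_1(R),c_1(R'))$. This exceeds $R\cdot R'$ for all $R\ne R'$ in $\cR$.

To each point we attach its \emph{type}. For each $j=1,\dots,k$, the type records the class whose special value is taken at order $j$, or records that the datum is \emph{generic}.

The entries of order less than $j$ determine which classes are active at order $j$. To see this, argue by induction on the area of $R$. For a regular class $R'$, these entries determine $\min(\cont(C_{R'}),j)$ whenever $r(R')\le j$. Since all contacts in Lemma~\ref{le:regular} are positive, that lemma involves the contacts only up to $r(R)-1$. So these entries also determine whether a class with $r(R)\le j$ is regular.

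\begin{prop}\label{prop:quasi}
The homotopy fiber of $\widehat\cU\to\cC$ is weakly equivalent to each of its fibers, through the inclusion.
\end{prop}
\begin{proof}
Let $\Delta\to\cC$ be a family over a closed disc. Call a subset $Y$ of $\Delta\times\GL_2(\C)\times P$ \emph{good} if the inclusion in $Y$ of each of its fibers over $\Delta$ is a weak equivalence. By the usual criterion for a quasifibration, it suffices to prove that the pullback $\widehat\cU_\Delta$ is always good. Fiber bundles over $\Delta$ are good. A union of two good open sets with good intersection is good \cite[\S10.7]{May}.

Partition $\Delta\times\GL_2(\C)\times P$ by type. The strata have the following properties.

\smallskip
\noindent(a) \emph{Each stratum is a fiber bundle over $\Delta$.} It is built one order at a time. At each order we either select one of a fixed number of distinct, continuously varying special values, or remove all of them.

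\smallskip
\noindent(b) \emph{The strata can be listed so that every initial union is open.} Order the types lexicographically, with ``generic'' first. Openness follows by induction on $j$, because each special locus of order $j$ is closed among the points with given earlier entries.

\smallskip
\noindent(c) \emph{Each stratum $Z$ has a neighborhood homeomorphic over $\Delta$ to $Z\times\C^s$}, where $s$ is the number of special entries. For each special order $j\ge2$, add a parameter $w_j$ to $f_j$. If order $1$ is special, multiply $g$ on the right by $\left(\begin{smallmatrix}1&0\\w_1&1\end{smallmatrix}\right)$. The point of $Z$ and the parameters can be recovered recursively, starting at order $1$. The recursion is continuous and is defined on an open set.

\smallskip
\noindent(d) \emph{The set $\widehat\cU_\Delta$ is open and is a union of strata.} It is open by Theorem~\ref{thm:model}. By Proposition~\ref{prop:classes}, only curves with class $R\in\cR$ can obstruct. Since $N(\min(a,r(R)))\le r(R)$, the implication \eqref{eq:robust} shows that such a curve does not obstruct if $\min(a,\cont)\le r(R)$. So an obstructing curve is some $C_R$ with $r(R)\le k$. As $a\le k+1$, the number $v(C_R)=\min(a,\cont(C_R))$ is determined by the type.

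\smallskip
Now build $\widehat\cU_\Delta$ by adding its strata in the order given by (b). Suppose that $Y=Y'\sqcup Z$, where $Y$ and $Y'$ are open and $Y'$ is good. Shrink the tube in (c) by a positive continuous function on $Z$, so that it becomes an open subset $T$ of $Y$. Then $T\cong Z\times\C^s$ and $T\cap Y'\cong Z\times(\C^s\setminus0)$ are good by (a). Hence $Y=Y'\cup T$ is good.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\cA^{\rm fr}\to\cA\times M$ be the principal $\GL_2(\C)$-bundle of $J$-complex frames. The map $\cC\to\cA^{\rm fr}$ given by $d\varphi(0)$ is a weak equivalence. Indeed, a smooth germ with given derivative is a contractible choice. In a compact family, $J$ can then be made equal to $\varphi_*i$ on a small ball. The change is $C^0$-small, so it stays in $\cA$, and it is trivial where $\varphi$ was already holomorphic.

The map $\widehat\cU\to\cU$ that sends $(J,\varphi,g,f)$ to $(J,\varphi\circ g\circ\sigma_f)$ is a trivial bundle with fiber $\GL_2(\C)\times P$. Along one of its fibers, $d\varphi(0)$ runs through all the frames at $p$ as $g$ varies. Therefore the square
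\[
\begin{array}{ccc}
\widehat\cU&\longrightarrow&\cU\\ \downarrow&&\downarrow\\ \cC&\longrightarrow&\cA\times M
\end{array}
\]
is homotopy cartesian. By Proposition~\ref{prop:quasi}, the homotopy fiber of $\cU\to\cA\times M$ at $(i,p)$ is the fiber of $\widehat\cU$ over $(i,\varphi)$. By Proposition~\ref{prop:classes}, this is the fiber $\cV_p$ of $\cV(a,M)$ over $p$.

Let $\cU_i$ be the set of unobstructed pairs with $J=i$. Recording the frame and the $k$-jet of the $x$-axis gives a weak equivalence $\cU_i\to\cV(a,M)$, since the coordinate changes that preserve these data form a convex set. Both spaces fiber over $M$, by homogeneity. The natural map from $\cU_i$ to the homotopy fiber of $\cU\to\cA$ is a map over $M$, and we have just seen that it is an equivalence on the homotopy fibers over $p$. So it is a weak equivalence, and Theorem~\ref{thm:model} finishes the proof. \qed

\section{Explicit homotopy types and cohomology rings}\label{se:explicit}

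\subsection{The ball and the plane}
Let $m$ and $n$ be the largest integers smaller than $\mu$ and $2\mu$ respectively.

\begin{thm}\label{thm:ball}
Let $M$ be $B(\mu)$ or $\CP^2(\mu)$. Assume that $\Emb(a,M)\neq\emptyset$, and that $a\le7$ or $a+1<3\mu$. Then $\Emb(a,M)\simeq\U(2)\times V$ for the ball and $\Emb(a,M)\simeq\PU(3)\times V$ for the plane, where
\[
V\simeq\begin{cases}
\text{a point}&\text{if }a<\mu,\\
S^{2m-3}&\text{if }\mu\le a<2\mu,\\
S^1\times S^1&\text{if }2\mu\le a\text{ and }\mu\le3,\\
S^{2m-3}\vee S^{2n-9}\vee S^{2n-8}&\text{if }2\mu\le a\text{ and }\mu>3 .
\end{cases}
\]
\end{thm}
\begin{proof}
The group $\U(2)$, respectively $\PU(3)$, acts on $\cV(a,M)$, and its orbit map to the frame bundle of $M$ is a homotopy equivalence. So $\cV(a,M)$ is equivalent to the product of this group with the set $V\subset P$ of unobstructed graphs $y=f(x)$ in affine coordinates.

A smooth curve has $v\le a$. If $a<\mu$, nothing obstructs and $V=P$.

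If $a\ge\mu$, the tangent line obstructs exactly when $f_2=\dots=f_m=0$. Here $m\ge2$, because \eqref{eq:robust} gives $\min(a,2)<\mu$. If moreover $a<2\mu$, no conic obstructs, and $V\simeq S^{2m-3}$.

Suppose that $a\ge2\mu$. Then \eqref{eq:robust} gives $\min(a,5)<2\mu$, so $n\ge5$. The class of conics is regular exactly when $f_2\ne0$. Its osculating curve then obstructs exactly when $f_5,\dots,f_n$ take prescribed values, which are continuous functions of $f_2,f_3,f_4$. Hence
\[
V_1=V\cap\{f_2\ne0\}\simeq S^1\times S^{2n-9}.
\]
If $\mu\le3$, then $m=2$ and $n=5$, so $V=V_1\simeq S^1\times S^1$.

If $\mu>3$, then $m\ge3$ and $n\ge2m$. The rest of $V$ is the hypersurface $V\cap\{f_2=0\}\simeq S^{2m-5}$, whose normal bundle is trivialized by $f_2$. So $V$ is the homotopy pushout of
\[
S^{2m-5}\longleftarrow S^1\times S^{2m-5}\longrightarrow S^1\times S^{2n-9}.
\]
The left map is the projection, and the right map is the identity on the first factor. The second component of the right map is null-homotopic, because $2m-4<2n-9$. Thus the right map factors, up to homotopy, through the projection to $S^1$.

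The pushout of the two projections is the join $S^{2m-5}*S^1=S^{2m-3}$, in which the circle is null-homotopic. Therefore
\[
V\simeq S^{2m-3}\vee\big((S^1\times S^{2n-9})/(S^1\times\mathrm{pt})\big)\simeq S^{2m-3}\vee S^{2n-9}\vee S^{2n-8}.\qedhere
\]
\end{proof}

\begin{cor}
Under the hypotheses of Theorem~\ref{thm:ball}, the integral cohomology ring of $\Emb(a,B(\mu))$ is $\Lambda(u_1,u_3)\otimes H^*(V;\Z)$, where $|u_j|=j$. Moreover:
\begin{enumerate}
\item If $5<a\le7$ and $c_M(a)<\mu\le\min(a,6)/2$, the space is equivalent to $\U(2)\times T^2$, and its fundamental group is $\Z^3$.
\item If $\mu>3$ and $2\mu\le a<3\mu-1$, its rational homotopy groups grow exponentially.
\end{enumerate}
\end{cor}
\begin{proof}
Only (2) needs a comment. There $\pi_*(\Omega V)\otimes\Q$ is the free graded Lie algebra on three generators, of degrees $2m-4$, $2n-10$ and $2n-9$.
\end{proof}

The range in (1) is non-empty for every $a\in(5,7]$ by \cite{MSch}. It lies directly above all but finitely many steps of the Fibonacci staircase.

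\subsection{The quadric}
\begin{thm}\label{thm:quadric}
Assume that $\Emb(a,Q(\mu))\neq\emptyset$, that $\mu\le2$, and that $3\mu\le a<4\mu-1$. Then
\[
\Emb(a,Q(\mu))\simeq\SO(3)\times\SO(3)\times T^2\times(S^1\vee S^1).
\]
In particular, its fundamental group is $(\Z/2)^2\times\Z^2\times F_2$, where $F_2$ is free of rank two.
\end{thm}
\begin{proof}
By \eqref{eq:robust} we have $\min(a,5)<3\mu$, so $a>5$ and $k\ge5$. Every $R\in\cR$ satisfies $\om(R)\le\min(a,c_1(R))$. Hence $C_R$ obstructs as soon as its special value is taken, and $\cV(a,Q(\mu))$ is the stratum on which all the data are generic. By Lemma~\ref{le:regular}, all five classes are regular there.

The first vector of the frame is tangent to neither ruling. The space of such vectors retracts onto a free orbit of $\SO(3)\times\SO(3)$. The second vector ranges over $\C\times\C^*$. The coefficient $f_3$ avoids one value, given by the class $(1,1)$. The coefficient $f_5$ avoids two distinct values, labelled by the classes $(2,1)$ and $(1,2)$, which we may normalize to $0$ and $1$. The other coefficients are free.
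\end{proof}

By \cite{FM}, the hypotheses hold for $a$ near $3+2\sqrt2$ and $\mu$ slightly larger than $c_M(a)$.

\appendix

\section{Local potentials}\label{se:appA}

Normalize $d^c$ so that $dd^c\log|f|$ is the current of integration on $\{f=0\}$. Then $\om_0=dd^cu$ for $u=\pi(|x|^2+|y|^2)/2$. Write $z_s=\delta_{e^{-s}}z$. The function $u(z_s)$ is jointly convex in $(s,\log|x|,\log|y|)$, and $\partial_su(z_s)=-a\,\ell(z_s)$. For $\rho>0$ and $z\neq0$, put
\[
G_\rho(z)=\min_{s\in\R}\big(u(z_s)+\rho as\big),\qquad G=G_1 .
\]
The minimum is attained where $\ell(z_s)=\rho$, so $G_\rho(z)$ is smooth in $(\rho,z)$. A partial minimum of a convex function is convex, so $G_\rho$ is plurisubharmonic (psh). It agrees with $u$ to first order along $\{\ell=\rho\}$, and
\[
G_\rho(\delta_tz)=G_\rho(z)+\rho a\log t .
\]
Thus $G_\rho=\rho\log\max(|x|^a,|y|)+O(1)$. By \eqref{eq:branches}, the integral of $d^cG_\rho$ over small circles around $0$ in the branches of a curve $C$ tends to $\rho\,v(C)$.

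\begin{proof}[Proof of Theorem~\ref{thm:criterion}(1)]
Take $\rho<1$ such that $C$ is transverse to $\{\ell=\rho\}$. By Stokes' theorem, the area of $C\cap\{\ell\le\rho\}$ is the integral of $d^cu=d^cG_\rho$ over its boundary. This is at least $\rho\,v(C)$, since $G_\rho$ is psh. Letting $\rho\to1$, we see that $C$ has area at least $v(C)$ in $\varphi(E)$. A closed curve cannot lie in $\varphi(E)$, so $\om(C)>v(C)$.
\end{proof}

\begin{lemma}\label{le:potential}
Given $0<t<1<\lambda$, there is a smooth strictly psh function $F_t$ on $\C^2$ such that
\begin{itemize}
\item $F_t-u\circ\delta_t^{-1}$ is constant on $\delta_tE$;
\item $F_t=u$ outside a compact subset of $\{\ell<\lambda\}$;
\item $\lambda a\log t-1\le F_t\le u+1$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $W_\rho(z)$ be the minimum of $u(z_s)+\rho as$ over $s\in[\log t,0]$. This function is psh, and $\rho a\log t\le W_\rho\le u$. Explicitly,
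\[
W_\rho(z)=\begin{cases}
u(z)&\text{if }\rho\le\ell(z),\\
G_\rho(z)&\text{if }\ell(z)\le\rho\le\ell(\delta_t^{-1}z),\\
u(\delta_t^{-1}z)+\rho a\log t&\text{if }\rho\ge\ell(\delta_t^{-1}z).
\end{cases}
\]
Fix $\lambda'\in(1,\lambda)$. Average $W_\rho$ over $\rho$ against a smooth probability density that is positive exactly on $(1,\lambda')$. By the formula above, the average is smooth, psh, and has the three listed properties. It is strictly psh outside the compact set $L=\{\ell\le1,\ \ell\circ\delta_t^{-1}\ge\lambda'\}$. Add a small multiple of $\chi|z|^2$, where $\chi=1$ near $L$ and $\chi$ is supported in $\{\ell<\lambda\}\setminus\delta_tE$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}(2)]
For $t$ in some interval $[t_0,1]$ with $t_0<1$, a small exact perturbation of $\Omega$ gives a form $\Omega_t$ that tames $J$ and satisfies $\varphi^*\Omega_t=dd^c(u\circ\delta_t^{-1})$ on $E$. This proves the claim for these $t$. In the chart $\varphi\circ\delta_{t_0}$, the form $\Omega_{t_0}$ equals $dd^cu$ on $\{\ell\le t_0^{-2}\}$. For $t<t_0$, replace $u$ there by the function $F_{t/t_0}$ of Lemma~\ref{le:potential}, with $\lambda=t_0^{-2}$.
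\end{proof}

\section{Positive currents}\label{se:appB}

Fix $(J,\varphi)\in\cC$ and a Hermitian metric. A $2$-form defines a function on the compact bundle of complex lines in $TX$, and inequalities between $2$-forms refer to these functions. A \emph{positive current} $T$ is a positive measure on this bundle. It is \emph{closed} if $\langle T,d\beta\rangle=0$ for all smooth $1$-forms $\beta$. The letter $K$ denotes large constants that do not depend on the small parameter $r$.

A closed positive current has no mass over a point. To see this, take coordinates centered at the point in which $J=i$ at the origin, and a cut-off function $\chi$. The exact forms $d(\chi(z/r)\,d^cu)$ are uniformly bounded and are positive at the origin. They tend to zero at every other point as $r\to0$.

Now let $\chi$ be a cut-off function in the chart $\varphi$, equal to $1$ near $0$. The form $\theta=d(\chi\,d^cG)$ on $X\setminus p$ is closed, and it is non-negative near $p$. For a closed positive current, define
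\[
\nu(T)=-\langle T,\theta\rangle\in[-\infty,\infty).
\]
By Stokes' theorem, $\nu([C])=v(C)$ for every curve $C$.

\subsection{Currents along a curve}
\begin{lemma}\label{le:thom}
Let $C$ be a curve. For small $r>0$ there are closed forms $\tau_r$, Poincar\'e dual to $C$ and supported within distance $Kr$ of $C$, with the following properties.
\begin{enumerate}
\item $\tau_r\ge-K$.
\item Near a smooth point of $C$, take coordinates $(z,w)$ with $C=\{w=0\}$ and $J=i$ along $C$. Then $\tau_r(\xi)\ge K^{-1}r^{-2}|dw|_\xi|^2-K$ for all complex lines $\xi$ based at points with $|w|\le r/K$.
\item On a fixed neighborhood of $p$ we have $\tau_r=dd^cu_r$. Here $u_r$ is the convolution of $\log|f|$ with a radial mollifier of size $r$, and $f$ is a reduced equation of $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose vector fields $Y_1,\dots,Y_N$ that span $TX$. We arrange that, near $p$, the first four are the coordinate fields and the others vanish. Let $g_s$ be the time-one flow of $\sum s_lY_l$. Let $\kappa$ be a smooth, compactly supported probability density on $\R^N$, positive at $0$ and radial in the first four variables. Put
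\[
\tau_r=\int(g_s)_*[C]\;r^{-N}\kappa(s/r)\,ds .
\]
The maps $s\mapsto g_s(q)$ are submersions near $s=0$, so $\tau_r$ is a smooth closed form. Property (3) is the Poincar\'e--Lelong formula.

At a point $q$, the form $\tau_r$ is an integral over points $q'\in C$ within distance $Kr$ of $q$. The weight of $q'$ is at most $Kr^{-4}$, and it is at least $K^{-1}r^{-4}$ within distance $r/K$. The relevant part of $C$ has area at most $Kr^2$. The integrand is an average of forms $\frac i2\eta\wedge\bar\eta$. Each $\eta:T_qX\to\C$ is real-linear and differs by $O(r)$ from a unit complex-linear form $\eta_0$, whose kernel is within $O(r)$ of $T_{q'}C$. On the line spanned by a unit vector $\zeta$, such a form takes the value
\[
|\eta_0(\zeta)|^2+O\big(r|\eta_0(\zeta)|+r^2\big)\ \ge\ \tfrac12|\eta_0(\zeta)|^2-Kr^2 .
\]
Integrating gives (1) and (2).
\end{proof}

\begin{lemma}\label{le:split}
The part of a closed positive current $T$ that lies over a curve $C$ is a non-negative multiple of $[C]$.
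\end{lemma}
\begin{proof}
The number $\langle T,\tau_r\rangle$ does not depend on $r$. By (1) and (2), near a smooth point of $C$,
\begin{equation}\label{eq:tangent}
\int_{|w|\le r}|dw|_\xi|^2\,dT(\xi)\le Kr^2 .
\end{equation}
So the part $T_C$ of $T$ over $C$ is tangent to $C$ there. Let $\chi_r$ be a function of $|w|/r$ that equals $1$ for $|w|\le r/2$ and $0$ for $|w|\ge r$. For a $1$-form $\beta$ supported in these coordinates,
\[
\langle T_C,d\beta\rangle=\lim_{r\to0}\langle T,\chi_r\,d\beta\rangle=-\lim_{r\to0}\langle T,d\chi_r\wedge\beta\rangle .
\]
By \eqref{eq:tangent} and the Cauchy--Schwarz inequality, the last term is at most $K$ times the square root of the mass of $T$ over $\{r/2\le|w|\le r\}$. This mass tends to zero. So $T_C$ is closed on the smooth part of $C$, which is connected, and it is a constant multiple of $[C]$ there. The finitely many singular points carry no mass.
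\end{proof}

We use a regularized maximum $\widetilde\max$, which equals the maximum when its arguments differ by at least $1$. It preserves psh and strictly psh functions \cite[I.5]{De}.

\begin{lemma}\label{le:bezoutcurrents}
If a closed positive current $T$ has no mass over a curve $C$, then $[T]\cdot[C]\ge0$. If moreover $C$ passes through $p$, then $[T]\cdot[C]\ge\nu(T)\,v(C)/a$.
\end{lemma}
\begin{proof}
Let $N_r$ be the $Kr$-neighborhood of $C$. The mass of $T$ over $N_r$ tends to zero, so the first claim follows from Lemma~\ref{le:thom}(1).

For the second claim, fix $0<\gamma<v(C)/a$. Let $U$ be a small closed ball around $0$ such that $C$ is smooth in $U\setminus0$. On the shell $U\setminus\frac12U$, the function $|f|$ is comparable to the distance to $C$. So on this shell
\[
u_r\ge\max(\log|f|,\ \log r-K).
\]
Moreover $u_r=\log|f|$ outside $N_r$, by the mean value property, and $u_r\le\log r+K$ inside $N_r$.

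Put $h_r=\gamma G+\log r+\psi$. Here $\psi$ is a fixed smooth function, equal to a large positive constant on $\frac34U$ and to a large negative constant near $\partial U$. Define
\[
U_r=\widetilde\max(u_r,h_r)\ \text{ on }U\setminus\tfrac12U,\qquad U_r=\widetilde\max(\log|f|,h_r)\ \text{ on }\tfrac34U\setminus0 .
\]
On the overlap these agree: outside $N_r$ their arguments coincide, and inside $N_r$ both equal $h_r$. The function $U_r$ is smooth on $U\setminus0$ and equals $u_r$ near $\partial U$. It equals $h_r$ near $0$, because $\log|f|\le(v(C)/a)G+O(1)$.

Let $\tilde\tau_r$ be $dd^cU_r$ on $U\setminus0$ and $\tau_r$ elsewhere. Inside $U$, negativity can only come from $dd^c\psi$, at points of the shell where $u_r\le h_r+1$. These points are within distance $O(r)$ of $C$. After enlarging $K$, we thus have $\tilde\tau_r\ge-K$ on $N_r$ and $\tilde\tau_r\ge0$ elsewhere.

The form $\tilde\tau_r-\gamma\theta$ vanishes near $p$, and it differs from $\tau_r$ by the differential of a smooth $1$-form on $X$. Hence
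\[
[T]\cdot[C]-\gamma\,\nu(T)=\langle T,\tilde\tau_r\rangle\ge-K\,T(N_r).
\]
Let $r\to0$, and then let $\gamma\to v(C)/a$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}(3)}
Let $(J,\varphi)$ be unobstructed, and let $\Omega_0\in\cS$ tame $J$.

\smallskip
\noindent\emph{An inequality for all currents.} We have $N(w)\sim w^2/2a$ and $r(jc_1)\sim ej^2/2$. By Lemma~\ref{le:exist}, there are cycles of class $jc_1$ with $v\ge(1-o(1))\,j\sqrt{ae}$. Since $[\om]^2=A^2/e>a$, for large $j$ we obtain a cycle $\Gamma=\sum n_lC_l$ and a number $\rho>0$ with
\[
[\om]=\rho\,\mathrm{PD}[\Gamma],\qquad\rho\,v(\Gamma)>a .
\]
Choose $\gamma>1$ such that $\rho\,v(\Gamma)>\gamma a$ and $\gamma\,v(C_l)<\om(C_l)$ for each $l$. We claim that
\begin{equation}\label{eq:positive}
\langle T,\Omega_0\rangle-\gamma\,\nu(T)>0
\end{equation}
for every closed positive current $T\ne0$. This holds for each $[C_l]$. By Lemma~\ref{le:split}, it remains to treat a current with no mass over $\Gamma$, and we may assume that $\nu(T)>0$. Lemma~\ref{le:bezoutcurrents} then gives
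\[
\langle T,\Omega_0\rangle=\rho\sum n_l\,[T]\cdot[C_l]\ge\frac{\rho\,v(\Gamma)}a\,\nu(T)>\gamma\,\nu(T).
\]

\smallskip
\noindent\emph{A singular taming form.} On the bundle of complex lines, consider the function equal to $\Omega_0+\gamma\theta$ away from $p$ and to $\Omega_0$ over $p$. It is lower semicontinuous, so it is an increasing limit of continuous functions. The closed positive currents of mass one form a compact set. By \eqref{eq:positive}, one of these continuous functions therefore has positive integral against all of them.

By the Hahn--Banach theorem, as in \cite{Su}, this function becomes positive after adding some $d\beta$. So $\Omega_1=\Omega_0+d\beta$ tames $J$ at $p$, and $\Omega_1+\gamma\theta$ tames $J$ on $X\setminus p$.

\smallskip
\noindent\emph{Making $\Omega_1$ K\"ahler near $p$} (compare \cite{MP}). Let $h$ be the positive Hermitian form such that $dd^ch$ is the $(1,1)$-part of $\Omega_1$ at $0$. Near $0$, write $\Omega_1=dd^ch+d\eta$ with $\eta=O(|z|)$. Choose a cut-off function $\zeta$ that vanishes near $0$, equals $1$ for $|z|\ge\epsilon$, and satisfies $|z|\,|d\zeta|\le\epsilon$. Replace $d\eta$ by $d(\zeta\eta)$.

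On $\{|z|\le\epsilon\}$, the $(1,1)$-part of the new form is $dd^ch+O(\epsilon)$, and $\theta\ge0$ there. So the taming properties persist. We now have
\[
\Omega_1+\gamma\theta=dd^c\Psi,\qquad\Psi=h+\gamma G,
\]
on $U\setminus0$, for some small closed ball $U$.

\smallskip
\noindent\emph{Inserting the ellipsoid.} Fix $\lambda\in(1,\gamma)$, and take $F_t$ from Lemma~\ref{le:potential}. Since $F_t\le u+1$, there is a constant $c$, independent of $t$, such that $F_t-c<\Psi-1$ near $\partial U$. On $\delta_tE$ we have
\[
F_t-c\ge\lambda a\log t-1-c,\qquad\Psi\le\gamma a\log t+K .
\]
So $F_t-c>\Psi+1$ on $\delta_tE$ when $t$ is small.

Let $\Omega$ be $dd^c\,\widetilde\max(F_t-c,\Psi)$ on $U$ and $\Omega_1+\gamma\theta$ elsewhere. This is a smooth closed form that tames $J$. It is cohomologous to $\Omega_0$, so the segment between them lies in $\cS$. Finally, $(\varphi\circ\delta_t)^*\Omega=\om_0$ on $E$. \qed

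\end{document}
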